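\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\fin}{f^{\rm in}}

\title{On the nonlinear stability of weakly relativistic galaxies.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the spherically symmetric Einstein--Vlasov system when the speed of light is large. We show that every smooth, compactly supported datum launches a global solution once the speed of light exceeds a threshold depending only on the height and support of the datum. We then prove that static solutions which decrease with the particle energy are nonlinearly stable under spherically symmetric perturbations, for all time and with an explicit rate. This covers the polytropes and the King model at small central redshift. The proof treats each level set of the distribution function as a free domain, and estimates the ADM mass by a duality gap.
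\end{abstract}

\section{Introduction}
This paper deals with self-gravitating clusters of stars that do not collide. In general relativity they are described by the Einstein--Vlasov system. Since the work of Zel'dovich and Podurets \cite{ZP} and of Ipser and Thorne \cite{IT}, static clusters have been expected to be stable when their central redshift is small and unstable when it is large. Had\v zi\'c and Rein \cite{HR1,HR2} proved that the second variation of the energy is coercive at small redshift, and Had\v zi\'c, Lin and Rein \cite{HLR} established both expectations for the linearized equations. The nonlinear problem has remained open, even in spherical symmetry; see the survey \cite{Rein}. To our knowledge, no nontrivial static solution was known to be nonlinearly stable, and data near one were not known to launch global solutions.

Indeed, the global existence theorems of \cite{RR1} and \cite{AKR} concern matter that disperses, and the Newtonian limit of \cite{RR2} concerns bounded time intervals. A variational approach was proposed by Wolansky \cite{Wol}, but Andr\'easson and Kunze \cite{AK} found errors in its central step. The Newtonian theory is much more complete. It begins with the linear criteria of \cite{Ant,DFB} and leads to the nonlinear results of Guo and Rein \cite{GR}, of Lemou, M\'ehats and Rapha\"el \cite{LMR1,LMR2}, and of Lemou \cite{Lem}.

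\subsection{The spherically symmetric model}
We set the gravitational constant to $1$ and put $\eps=c^{-2}$, where $c$ is the speed of light. The metric is
$$-c^2e^{2\mu}dt^2+e^{2\lambda}dr^2+r^2(d\vartheta^2+\sin^2\vartheta\,d\phi^2).$$
The distribution function $f(t,x,v)\ge0$, with $x,v\in\R^3$, depends only on $t$ and on
$$r=|x|,\qquad w=x\cdot v/r,\qquad L=|x\times v|^2 .$$
With $\la v\ra=\sqrt{1+\eps|v|^2}$, the equations are
\begin{equation}\label{EV}
\begin{cases}
\partial_tf+e^{\mu-\lambda}\dfrac{v}{\la v\ra}\cdot\nabla_xf-\Bigl(w\,\partial_t\lambda+\dfrac1\eps e^{\mu-\lambda}\mu'\la v\ra\Bigr)\dfrac xr\cdot\nabla_vf=0,\\[2mm]
e^{-2\lambda}=1-\dfrac{2\eps m}{r},\qquad \mu'=\eps e^{2\lambda}\Bigl(\dfrac m{r^2}+4\pi\eps rp\Bigr),\qquad \mu(t,\infty)=0 .
\end{cases}
\end{equation}
Here a prime denotes $\partial_r$, and
$$\rho=\int\la v\ra f\,dv,\qquad j=\int wf\,dv,\qquad p=\int\frac{w^2}{\la v\ra}f\,dv,\qquad m=\int_{|y|<r}\rho\,dy .$$
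It follows that
\begin{equation}\label{lam}
\lambda'=\eps e^{2\lambda}\Bigl(4\pi r\rho-\frac m{r^2}\Bigr),\qquad \partial_t\lambda=-4\pi\eps re^{\lambda+\mu}j,\qquad \partial_tm=-4\pi r^2e^{\mu-\lambda}j .
\end{equation}
The ADM mass $M=m(t,\infty)$ and the particle number $\mathcal N=\iint e^\lambda f\,dx\,dv$ are conserved. A rescaling of $t$, $v$ and $f$ turns \eqref{EV} into the usual system with $c=1$.

We consider static solutions $(f_0,\lambda_0,\mu_0)$ of the form
\begin{equation}\label{static}
f_0=\varphi(E,L),\qquad E=\eps^{-1}\bigl(e^{\mu_0}\la v\ra-1\bigr),
\end{equation}
with $\varphi$ nonincreasing in $E$. Fix any bound $K$ on the height and support of $f_0$ and of the initial datum $\fin$. Under a mild further hypothesis on $\varphi$, we prove that for $\eps\le\eps_0(K)$ the solution $f$ is global and
\begin{equation}\label{intro}
\sup_{t\ge0}\|f(t)-f_0\|_{L^1(\R^6)}\le C(K)\,\|\fin-f_0\|_{L^1(\R^6)}^{1/2}.
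\end{equation}
The precise statements are Theorems \ref{thm:global} and \ref{thm:stab}. Nothing is assumed about the solution at positive times, and $\fin$ need not have the same mass or Casimirs as $f_0$. Some weak field condition is needed, in view of the instability found in \cite{HLR}. We do not treat perturbations without symmetry.

\subsection{A free boundary problem for each level set}
Our approach is related to the work of Cullen and Sedjro \cite{CS} on axisymmetric vortices with a free boundary. They prescribe the distribution of the conserved quantities and take the region filled by the fluid as an unknown. In the variable $s={\rm const}-1/(2r^2)$, the squared angular momentum is dual to $s$, and stability means that the potential is convex. Duality then splits the free boundary problem into one-dimensional minimizations, one in each column, and a twist condition makes up for the lack of strict convexity.

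Following them, we prescribe the distribution of the conserved quantities and use duality, here in phase space. The column problem, the twist condition and the variable $s$ below resemble theirs. For fixed $L$, the flow of \eqref{EV} preserves area in the plane of $r$ and $\xi=e^\lambda w$. Each level set of $f$ is therefore a free domain of prescribed area. In the column over a given radius, the optimal section minimizes a cubic polynomial. If $\ell$ is the isotropic radius of the static metric, then the potential in this polynomial turns out to be convex in $s=-1/(2\ell^2)$, with $L$ as the dual variable. This convexity forces the duality gap to exceed the gravitational energy that a rearrangement can release.

\subsection{Challenges and plan of the paper}
There are two difficulties. First, the ADM mass depends on $f$ through a nonlinear differential equation, and the relativistic corrections must be absorbed by a Newtonian inequality that has room to spare. Second, these corrections are small only while the field is weak. Conservation laws do not prevent a small amount of mass from forming a strong field at a small scale, so we need bounds on the momenta that are uniform in time. For the Vlasov--Poisson system such bounds are due to Horst \cite{Horst}. In the relativistic case there is an extra force, exerted by the matter that a particle crosses, and its pointwise bound is not integrable at large radii. We use its sign on outgoing orbits and a flux identity on ingoing ones.

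Section \ref{sec:not} collects the notation. In section \ref{sec:der} we derive the equations of the characteristics and an expansion of the mass. Section \ref{sec:dual} contains the duality argument. Section \ref{sec:bounds} gives the uniform bounds, and section \ref{sec:stab} the stability theorem.

Two techniques are borrowed from elsewhere. The computation along monotone maps in Lemma \ref{le:transport} is of the kind introduced by McCann \cite{McC} and used for radial steady states in \cite{CCH}. Integrating conservation laws along a characteristic is a familiar device for \eqref{EV}; see \cite{RRS}.

\section{Notation and Definitions}\label{sec:not}
\begin{itemize}
\item $K\ge1$ and $P\ge2K$ are constants. In section \ref{sec:bounds}, $P$ is chosen in terms of $K$. Outside that section, $C$ and the constants in $O(\cdot)$ depend only on $K$ and $P$, and $\eps$ is small in terms of $K$ and $P$.

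\item All functions on $\R^6$ are spherically symmetric. We have $dx\,dv=4\pi^2dr\,dw\,dL$, $dv=\pi r^{-2}dw\,dL$ and $|v|^2=w^2+L/r^2$.

\item $\mathcal D_K$ is the set of $f\in C^1_c(\R^6)$ with $0\le f\le K$ and support in $\{|x|\le K,\ |v|\le K\}$. By \cite[Theorems 3.1 and 3.2]{RR1}, each $\fin\in\mathcal D_K$ with $2\eps m/r<1$ launches a unique maximal regular solution of \eqref{EV}. It is global if $|v|$ stays bounded on the support of $f$.

\item $\mathcal S_K$ is the set of static solutions \eqref{static}, with $\varphi$ Borel and $\lambda_0,\mu_0\in C^1$, such that:
\begin{itemize}
\item[(A1)] $0\le\varphi\le K$, and $f_0$ vanishes outside $\{|x|\le K,\ |v|\le K\}$;
\item[(A2)] $\varphi$ is nonincreasing in $E$;
\item[(A3)] either $\varphi$ is $K$-Lipschitz in $E$, or $\varphi$ is independent of $L$ and $M_0\ge1/K$.
\end{itemize}
The subscript $0$ on $\rho,p,m,M,\mathcal N$ refers to $f_0$.

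\item $\mathcal A_P$ is the set of Borel functions $0\le f\le K$ with bounded support, on which $|v|\le P$ and $L\le K^4$. For such $f$ we have $m'\le C\min(r^2,1)$. Hence $m/r\le C$ and $\lambda=O(\eps)$.

\item To $f\in\mathcal A_P$ we associate $F(r,\xi,L)=f(r,e^{-\lambda}\xi,L)$, where $\lambda$ is computed from $f$. In the same way $F_0$ is associated to $f_0$. We regard $E$ as a function of $(r,\xi,L)$ through $w=e^{-\lambda_0}\xi$, so that $F_0=\varphi(E,L)$.

\item $\mathcal C_P$ is the set of Borel functions $0\le g(r,\xi,L)\le K$ with bounded support, contained in
$$\Omega=\{\xi^2+L/r^2\le2P^2,\ L\le K^4\}.$$
It contains $F$ for every $f\in\mathcal A_P$. We call $g$ a \emph{rearrangement} of $F_0$ if, for almost every $L$, the functions $g(\cdot,\cdot,L)$ and $F_0(\cdot,\cdot,L)$ are equimeasurable for $dr\,d\xi$.

\item We write $[g](r)=4\pi^2\iint g\,d\xi\,dL$ and $\|g\|_1=\int_0^\infty[\,|g|\,]dr$. The norm of $L^2((0,\infty),dr)$ is $\|\cdot\|$. For $g\in\mathcal C_P$ we have $[g]\le C$, and we set
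\begin{gather*}
N_0(r)=\int_0^r[F_0],\qquad \Delta_g(r)=\int_0^r[g-F_0],\\
\sigma_g=[\,|g-F_0|\,],\qquad G(g)=\int_0^\infty[E(g-F_0)]\,dr .
\end{gather*}
Hardy's inequality $\|h/r\|\le2\|h'\|$, valid when $h(0)=0$, gives $\|\Delta_g/r\|\le2\|\sigma_g\|$.
\end{itemize}

For $f_0\in\mathcal S_K$, the field equations give
\begin{equation}\label{stat1}
|\lambda_0|+|\mu_0|+r|\lambda_0'|+r|\mu_0'|\le C\eps,\qquad m_0'=(1+O(\eps))N_0',\qquad |E|\le C\ \text{ on }\Omega .
\end{equation}
We also recall the generalized Tolman--Oppenheimer--Volkoff equation
$$(r^2p_0)'=-r^2\mu_0'\Bigl(p_0+\frac{\rho_0}\eps\Bigr)+\frac1r\int\frac{Lf_0}{\la v\ra}\,dv ,$$
which is obtained by writing $r^2p_0$ as an integral in $(E,L)$ and differentiating. Together with \eqref{stat1} it yields
\begin{equation}\label{stat2}
r^4p_0\le Cr^2m_0',\qquad |(r^4p_0)'|\le Crm_0' .
\end{equation}

\section{Derivation of the equations in canonical variables}\label{sec:der}
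Along a characteristic of \eqref{EV}, $L$ is constant and
$$\dot r=e^{\mu-\lambda}\frac w{\la v\ra},\qquad \dot w=-w\,\partial_t\lambda-\frac1\eps e^{\mu-\lambda}\mu'\la v\ra+e^{\mu-\lambda}\frac L{r^3\la v\ra}.$$
If $L>0$, the characteristic does not reach $r=0$. Let $d\tau=e^\mu dt/\la v\ra$ be the proper time and set $U=dr/d\tau=e^{-\lambda}w$. For a second particle at the same point, with momentum $\bar v$, put $D=\bar w\la v\ra-w\la\bar v\ra$.

\begin{lemma}\label{le:char}
Consider a regular solution and a value $L>0$.
\begin{enumerate}
\item[(i)] The characteristic flow in the variables $(r,\xi)$ preserves $dr\,d\xi$.
\item[(ii)] Let $\Theta=\int D^2f(\bar v)\la\bar v\ra^{-1}d\bar v\ge0$. Along each characteristic,
\begin{align}
\frac{dU}{d\tau}&=-\frac m{r^2}+\frac L{r^3}\Bigl(1-\frac{3\eps m}r\Bigr)-4\pi\eps r\Theta,\label{dU}\\
\frac{dm}{d\tau}&=-4\pi r^2e^{-\lambda}\int Df(\bar v)\,d\bar v .\label{dm}
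\end{align}
\end{enumerate}
\end{lemma}

\begin{proof}
In the variables $(r,\xi)$, the characteristic equations are Hamilton's equations for $\eps^{-1}e^\mu\bigl(1+\eps(e^{-2\lambda}\xi^2+L/r^2)\bigr)^{1/2}$. This gives (i).

Next, $\dot U=e^{-\lambda}(\dot w-w\,\partial_t\lambda-\lambda'\dot rw)$. By \eqref{EV} and \eqref{lam},
$$\frac{dU}{d\tau}=-\frac m{r^2}\bigl(\la v\ra^2-\eps w^2\bigr)+e^{-2\lambda}\frac L{r^3}-4\pi\eps r\bigl(p\la v\ra^2-2jw\la v\ra+\rho w^2\bigr).$$
The first bracket equals $1+\eps L/r^2$ and the last one equals $\Theta$, which proves \eqref{dU}. Finally, \eqref{lam} gives $dm/d\tau=4\pi r^2e^{-\lambda}(\rho w-j\la v\ra)$, which is \eqref{dm}.
\end{proof}

\begin{lemma}\label{le:dist}
If $f_0\in\mathcal S_K$ and $f\in\mathcal A_P$, then
$$\tfrac12\|f-f_0\|_{L^1(\R^6)}\le\|F-F_0\|_1\le2\|f-f_0\|_{L^1(\R^6)}.$$
\end{lemma}

\begin{proof}
We have $\|F-F_0\|_1=\iint e^\lambda|f-\tilde f_0|\,dx\,dv$, where $\tilde f_0(r,w,L)=f_0(r,e^{\lambda-\lambda_0}w,L)$. By (A2), $f_0$ is a nonincreasing function of $|w|$, so that
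$$\int|\tilde f_0-f_0|\,dw=|e^{\lambda_0-\lambda}-1|\int f_0\,dw .$$
Moreover $|\lambda-\lambda_0|\le C\eps|m-m_0|/r\le C\eps\|f-f_0\|_{L^1}/r$, and $\iint f_0/r\,dx\,dv\le C$. Hence $\|\tilde f_0-f_0\|_{L^1}\le C\eps\|f-f_0\|_{L^1}$. Since $e^\lambda=1+O(\eps)$, the result follows.
\end{proof}

\begin{proposition}\label{prop:exp}
For $f_0\in\mathcal S_K$ and $f\in\mathcal A_P$, set $\mathcal H(f)=\eps^{-1}\bigl((M-\mathcal N)-(M_0-\mathcal N_0)\bigr)$. Then
\begin{equation}\label{exp}
\Bigl|\mathcal H(f)-G(F)+\tfrac12\|\Delta_F/r\|^2\Bigr|\le C\eps\|\sigma_F\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
Write $\Delta=\Delta_F$, $\sigma=\sigma_F$ and $\delta=m-m_0$. We have $m'=[a(m)F]$ and $m_0'=[a(m_0)F_0]$, where
$$a(m)=A^{1/2}\bigl(1+\eps(A\xi^2+L/r^2)\bigr)^{1/2},\qquad A=1-2\eps m/r .$$
On $\Omega$, and for values of $m$ with $m/r\le C$,
$$a=1+O(\eps),\qquad \partial_ma=-\frac\eps r\,e^\lambda\Bigl(\la v\ra+\frac{\eps w^2}{\la v\ra}\Bigr),\qquad \partial_m^2a=O(\eps^2/r^2).$$
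In particular $|\delta'-\Delta'|\le C\eps(\sigma+|\delta|/r)$. Hardy's inequality then gives
\begin{equation}\label{hardy}
\|\delta/r\|\le C\|\sigma\|,\qquad \|(\delta-\Delta)/r\|\le C\eps\|\sigma\| .
\end{equation}
By the field equations,
$$[F_0\,\partial_ma(m_0)]=-4\pi\eps re^{2\lambda_0}(\rho_0+\eps p_0)=-(\lambda_0+\mu_0)' .$$
Also $e^{\lambda_0+\mu_0}a(m_0)=1+\eps E$. We expand $a(m)$ about $m_0$ and obtain
$$\bigl(e^{\lambda_0+\mu_0}\delta\bigr)'=[(1+\eps E)(F-F_0)]-\eps\frac\delta r\bigl(\Delta'+O(\eps)\sigma\bigr)+O\Bigl(\frac{\eps^2\delta^2}{r^2}\Bigr).$$
Integrate over $(0,\infty)$. The left side gives $M-M_0$, and the first term on the right gives $\mathcal N-\mathcal N_0+\eps G(F)$. Since $\int_0^\infty\Delta\Delta'/r\,dr=\frac12\|\Delta/r\|^2$, the estimate \eqref{exp} follows from \eqref{hardy}.
\end{proof}

\section{Duality Methods and the Minimization of the Mass}\label{sec:dual}
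Throughout this section $f_0\in\mathcal S_K$, and $g\in\mathcal C_P$ is a rearrangement of $F_0$. We show that the term $G$ in \eqref{exp} dominates the other two, whether or not $g$ is close to $F_0$.

\begin{theorem}\label{thm:coer}
There exist $\eps_0>0$, $\kappa\in(0,1)$ and $C$, depending only on $K$ and $P$, such that for $\eps\le\eps_0$,
\begin{equation}\label{coer}
\tfrac12\|\Delta_g/r\|^2\le(1-\kappa)G(g),\qquad \|\sigma_g\|^2+\|g-F_0\|_1^2\le CG(g).
\end{equation}
Consequently, if $f\in\mathcal A_P$ and $F$ is a rearrangement of $F_0$, then
$$M-M_0\ge C^{-1}\eps\,\|f-f_0\|_{L^1(\R^6)}^2 .$$
\end{theorem}

\subsection{Primal and dual formulation of the problem}
For $\alpha=(q,L)\in(0,K)\times(0,K^4)$, we define the \emph{layers}
$$S_\alpha=\{(r,\xi):g(r,\xi,L)>q\},\qquad S^0_\alpha=\{(r,\xi):F_0(r,\xi,L)>q\},$$
and we set $d\nu=4\pi^2dq\,dL$. For almost every $\alpha$ the two layers have the same area. We discard those $\alpha$ for which this fails or the area is zero. By (A2), up to a null set,
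$$S^0_\alpha=\{E<E_\alpha\},\qquad E_\alpha=\sup\{e:\varphi(e,L)>q\},$$
and $|E_\alpha|\le C$ by (A1) and \eqref{stat1}.

The primal problem is to minimize $\int_SE\,dr\,d\xi$ over all sets $S$ of area $|S^0_\alpha|$. Its dual is to maximize $e|S^0_\alpha|-\int(e-E)_+\,dr\,d\xi$ over $e\in\R$, and $E_\alpha$ is a maximizer. The duality gap of $S_\alpha$ is
$$G_\alpha=\int_{S_\alpha}E-\int_{S^0_\alpha}E=\int_{S_\alpha\triangle S_\alpha^0}|E-E_\alpha|\,dr\,d\xi .$$
By the layer cake formula, $G(g)=\int G_\alpha\,d\nu$.

Put $Z(r)=\eps^{-1}\bigl((1+\eps E_\alpha)^2e^{-2\mu_0}-1\bigr)$, so that $|Z|\le C$. With $w=e^{-\lambda_0}\xi$, we have the identity
\begin{equation}\label{factor}
E-E_\alpha=\frac{e^{2\mu_0}}{2+\eps(E+E_\alpha)}\Bigl(w^2+\frac L{r^2}-Z\Bigr).
\end{equation}
The first factor is positive everywhere, and equals $\frac12+O(\eps)$ on $\Omega$.

Given $\eta\in(0,K^4]$, we use the superscripts $<$ and $>$ for the contributions of $\{L<\eta\}$ and $\{L\ge\eta\}$ to $G$, $\sigma_g$ and $\Delta_g$.

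\begin{lemma}\label{le:gap}
We have $\|\sigma_g^<\|^2\le C\sqrt\eta\,G^<$ and $\|\sigma_g^>\|^2\le CG^>$.
\end{lemma}

\begin{proof}
Fix $r$. Let $t_\alpha$ be the length of the section of $S_\alpha\triangle S^0_\alpha$ over $r$, and let $\gamma_\alpha$ be the integral of $|E-E_\alpha|$ over that section. We may assume $L/r^2\le2P^2$, since otherwise $t_\alpha=0$. By \eqref{factor}, on $\Omega$,
$$E-E_\alpha=(\tfrac12+O(\eps))(\xi^2-y),\qquad y=e^{2\lambda_0}(Z-L/r^2).$$
For every real $y$ we have $|\xi^2-y|\ge|y|^{1/2}\bigl||\xi|-y_+^{1/2}\bigr|$. Hence the integral of $|\xi^2-y|$ over a set of length $t$ is at least $|y|^{1/2}t^2/8$. It follows that
$$t_\alpha^2\le C\gamma_\alpha\,|E_\alpha-E(r,0,L)|^{-1/2}.$$
Since $\sigma_g(r)=\int t_\alpha\,d\nu$ and $G_\alpha=\int\gamma_\alpha\,dr$, by the Cauchy--Schwarz inequality it suffices to prove
\begin{equation}\label{weight}
\int_{\{L<\eta,\ L\le2P^2r^2\}}|E_\alpha-E(r,0,L)|^{-1/2}\,d\nu\le C\sqrt\eta
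\end{equation}
for all $r>0$ and $\eta\le K^4$.

If $\varphi$ is $K$-Lipschitz in $E$, then $|q-\tilde q|\le K|E_{(q,L)}-E_{(\tilde q,L)}|$. The integral in $q$ is therefore at most $C$, and \eqref{weight} follows.

Suppose instead that $\varphi$ is independent of $L$ and $M_0\ge1/K$. Then $E_\alpha$ depends only on $q$, while $\partial_LE(r,0,L)\ge C^{-1}r^{-2}$. So the integral in $L$ is at most $Cr\sqrt\eta$, which settles the case $r\le2K$. By (A1), $E_\alpha\le E(K,0,0)$. For $r>2K$ we thus get
$$E(r,0,L)-E_\alpha\ge E(2K,0,0)-E(K,0,0)\ge C^{-1},$$
because $\mu_0'\ge\eps M_0/r^2$ on $(K,2K)$. This proves \eqref{weight}.
\end{proof}

\subsection{The column problem and the twist condition}
The isotropic radius $\ell(r)$ is defined by
$$\ell'/\ell=e^{\lambda_0}/r,\qquad \ell/r\to1\ \text{ as }r\to\infty .$$
Since $\int_0^\infty(e^{\lambda_0}-1)\,dr/r\le C\eps$, both $\ell/r$ and $\ell'$ are $1+O(\eps)$. Put $\zeta=\xi/\ell'=wr/\ell$, so that $d\ell\,d\zeta=dr\,d\xi$. For a fixed layer, set
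$$V=\frac{L-r^2Z}{2\ell^2}.$$
Then $w^2+L/r^2-Z=(\ell/r)^2(\zeta^2+2V)$. By \eqref{factor}, $S^0_\alpha=\{\zeta^2/2+V<0\}$ and
\begin{equation}\label{newt}
G_\alpha\ge(1-C\eps)\int_{S_\alpha\triangle S^0_\alpha}\Bigl|\frac{\zeta^2}2+V\Bigr|\,d\ell\,d\zeta .
\end{equation}
In the column over $\ell$, the integral of $\zeta^2/2+V$ over a section of length $n$ is at least
$$\Pi(n,\ell)=\frac{n^3}{24}+nV(\ell).$$
The minimizer of $\Pi(\cdot,\ell)$ on $[0,\infty)$ is $n_0=(-8V)_+^{1/2}$. This is the length of the section of $S^0_\alpha$.

The next lemma is the twist condition. With $s=-1/(2\ell^2)$, it says that $dV/ds=Y-L$ is nondecreasing, at a rate fixed by the distribution of the particles.

\begin{lemma}\label{le:twist}
The function $Y=\ell^3\,dV/d\ell+L$ is locally Lipschitz in $r$, and
$$Y'=(1+O(\eps))(N_0+rN_0'),\qquad Y=rN_0+O(\eps)\,r(N_0+rN_0').$$
\end{lemma}

\begin{proof}
Since $\ell\,d/d\ell=re^{-\lambda_0}d/dr$, we have $Y=r^2Z(1-e^{-\lambda_0})-\frac12r^3e^{-\lambda_0}Z'$. Moreover
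$$Z'=-2(1+\eps Z)\frac{\mu_0'}\eps,\qquad 1-e^{-\lambda_0}=\frac{2\eps m_0}{r(1+e^{-\lambda_0})}.$$
Hence $Y=\beta_1\,rm_0+\eps\beta_2\,r^4p_0$, where
$$\beta_1=\frac{2\eps Z}{1+e^{-\lambda_0}}+(1+\eps Z)e^{\lambda_0},\qquad \beta_2=4\pi(1+\eps Z)e^{\lambda_0}.$$
By \eqref{stat1}, $\beta_1=1+O(\eps)$, $\beta_2=O(1)$ and $r|\beta_1'|+r|\beta_2'|\le C\eps$. We conclude with \eqref{stat2} and $m_0'=(1+O(\eps))N_0'$.
\end{proof}

\subsection{A step towards the proof of Theorem \ref{thm:coer}}
Let $n(\ell)$ be the length of the section of $S_\alpha$, measured in $\zeta$. Let $T$ be the nondecreasing map that pushes $n_0\,d\ell$ forward to $n\,d\ell$. Since $L>0$ and $g\in\mathcal C_P$, both measures have compact support in $(0,\infty)$. We may thus take $T$ bounded and bounded away from zero. For $k=1,2$ put
$$B_k(\ell_0,\ell)=V(\ell)-V(\ell_0)-\frac{\ell_0}k\Bigl(1-\frac{\ell_0^k}{\ell^k}\Bigr)\frac{dV}{d\ell}(\ell_0).$$
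This is the height of $V$ above its tangent line in the variable $\ell^{-k}$.

\begin{lemma}\label{le:transport}
For $k=1,2$,
$$\int_{S_\alpha\triangle S^0_\alpha}\Bigl|\frac{\zeta^2}2+V\Bigr|\,d\ell\,d\zeta\ge\int B_k(\ell,T(\ell))\,n_0(\ell)\,d\ell .$$
\end{lemma}

\begin{proof}
In this proof primes denote derivatives in $\ell$, taken almost everywhere. The left side is at least $\int\bigl(\Pi(n,\ell)-\Pi(n_0,\ell)\bigr)d\ell$. Put $x=\ell/T$ and $\chi=\ell(1-x^k)/k$. We have $n(T)T'=n_0$ almost everywhere on $\{n_0>0\}$, so the last integral equals
$$\int B_k(\ell,T)\,n_0\,d\ell+\int V'\chi\,n_0\,d\ell+\frac1{24}\int_{\{n_0>0\}}n_0^3\Bigl(\frac1{T'^2}-1\Bigr)d\ell .$$
The function $n_0^3$ is $C^1$ with compact support, and $(n_0^3)'=-12V'n_0$. The function $\chi$ has bounded variation, and the singular part of its derivative is nonnegative because $T$ is nondecreasing. Integrating by parts,
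$$\int V'\chi\,n_0\,d\ell\ge\frac1{12}\int n_0^3\Bigl(\frac1k-\frac{k+1}kx^k+x^{k+1}T'\Bigr)d\ell .$$
By the inequality of arithmetic and geometric means, $x^{k+1}T'+\frac12T'^{-2}\ge\frac32x^{2(k+1)/3}$. It remains to check that
$$\frac32x^{2(k+1)/3}-\frac{k+1}kx^k+\frac1k-\frac12\ge0 .$$
For $k=2$ the left side vanishes. For $k=1$ it is $\frac12(3x^{4/3}+1-4x)$, which is nonnegative by the same inequality.
\end{proof}

Let $\gamma^\alpha$ be the plan $({\rm id},T)_\#(n_0\,d\ell)$, written in terms of the corresponding radii $(r_0,r)$. Let $I$ be the interval with endpoints $r_0$ and $r$, and define
$$b(r_0,r)=\int_I\Bigl|\frac1y-\frac1r\Bigr|N_0'(y)\,dy=\int_I\frac{|N_0(y)-N_0(r_0)|}{y^2}\,dy .$$

\begin{proposition}\label{prop:layer}
We have
\begin{equation}\label{layer}
\int\Bigl(b+\frac L2\Bigl(\frac1r-\frac1{r_0}\Bigr)^2\Bigr)d\gamma^\alpha\le(1+C\eps)\,G_\alpha
\end{equation}
and
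\begin{equation}\label{grav}
\tfrac12\|\Delta_g/r\|^2\le\iint b\,d\gamma^\alpha\,d\nu .
\end{equation}
\end{proposition}

\begin{proof}
1. Put $Y_k=\ell^{k+1}dV/d\ell$. By Fubini's theorem,
\begin{equation}\label{Bk}
B_k(\ell(r_0),\ell(r))=\frac1k\int_I\bigl|\ell(y)^{-k}-\ell(r)^{-k}\bigr|\,Y_k'(y)\,dy .
\end{equation}
The kernel equals $(1+O(\eps))|y^{-k}-r^{-k}|$, as one sees by comparing derivatives. Let
$$h(r_0,r)=\int_I\Bigl|\frac1y-\frac1r\Bigr|\frac{N_0(y)}y\,dy .$$
We have $Y_2=Y-L$, and so $Y_2'\ge(1-C\eps)N_0$ by Lemma \ref{le:twist}. As $|y^{-2}-r^{-2}|\ge y^{-1}|y^{-1}-r^{-1}|$, \eqref{Bk} gives $B_2\ge h/3$. By \eqref{newt} and Lemma \ref{le:transport},
\begin{equation}\label{hbound}
\int h\,d\gamma^\alpha\le4G_\alpha .
\end{equation}

2. Next, $Y_1=(Y-L)/\ell$. By Lemma \ref{le:twist},
$$Y_1'=\frac1\ell\Bigl(Y'-e^{\lambda_0}\frac{Y-L}r\Bigr)\ge(1-C\eps)\Bigl(N_0'+\frac L{r^2}\Bigr)-C\eps\frac{N_0}r .$$
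Inserting this in \eqref{Bk}, we get
$$B_1\ge(1-C\eps)\Bigl(b+\frac L2\Bigl(\frac1r-\frac1{r_0}\Bigr)^2\Bigr)-C\eps h .$$
Now \eqref{layer} follows from \eqref{newt}, Lemma \ref{le:transport} and \eqref{hbound}.

3. The measure $\gamma=\int\gamma^\alpha d\nu$ has marginals $[F_0]\,dr_0$ and $[g]\,dr$. Under $\gamma$, the law of $N_0(r_0)$ is Lebesgue measure on $[0,\mathcal N_0]$. Fix $y>0$. If $\Delta_g(y)>0$, the set $\{r<y<r_0\}$ has $\gamma$-measure at least $\Delta_g(y)$. The integral of $N_0(r_0)-N_0(y)$ over this set is then at least $\Delta_g(y)^2/2$. If $\Delta_g(y)<0$, the same reasoning applies to $\{r_0<y<r\}$. In both cases
$$\int_{\{y\in I\}}|N_0(y)-N_0(r_0)|\,d\gamma\ge\tfrac12\Delta_g(y)^2 .$$
Divide by $y^2$ and integrate in $y$ to obtain \eqref{grav}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:coer}}
Write $G=G(g)$. Lemma \ref{le:gap} with $\eta=K^4$ gives $\|\sigma_g\|^2\le CG$. Since $g$ and $F_0$ have the same integral and $F_0$ vanishes for $r>K$,
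$$\|g-F_0\|_1=2\int_0^K[(F_0-g)_+]\,dr\le C\|\sigma_g\| .$$
This proves the second inequality in \eqref{coer}.

For the first one, Hardy's inequality and Lemma \ref{le:gap} give
$$\tfrac12\|\Delta_g/r\|^2\le4\|\sigma_g^<\|^2+4\|\sigma_g^>\|^2\le C_1\sqrt\eta\,G+C_1G^>,$$
with $C_1\ge1$ independent of $\eta$. Fix $\eta$ so that $C_1\sqrt\eta\le1/4$. If $G^>\le G/(4C_1)$, then $\frac12\|\Delta_g/r\|^2\le G/2$, as required.

Assume now that $G^>>G/(4C_1)$. Since $y^2N_0'(y)\le C$, we have $b\le C(1/r-1/r_0)^2$. Hence there is $\theta\in(0,1)$, depending only on $K$ and $P$, such that \eqref{layer} yields
$$\int b\,d\gamma^\alpha\le(1+C\eps)(1-\theta)G_\alpha\qquad\text{whenever }L\ge\eta .$$
For $L<\eta$ we use \eqref{layer} without the term in $L$. By \eqref{grav},
$$\tfrac12\|\Delta_g/r\|^2\le(1+C\eps)(G-\theta G^>)\le(1+C\eps)\Bigl(1-\frac\theta{4C_1}\Bigr)G .$$
So \eqref{coer} holds with $\kappa=\theta/(8C_1)$ when $\eps$ is small.

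If $F$ is a rearrangement of $F_0$, then $\mathcal N=\mathcal N_0$. Proposition \ref{prop:exp} and \eqref{coer} give $M-M_0\ge\eps(\kappa-C\eps)G(F)$. The last assertion follows from \eqref{coer} and Lemma \ref{le:dist}. \qed

\section{Some uniform bounds}\label{sec:bounds}
We now show that solutions never leave the class to which section \ref{sec:dual} applies. No static solution is involved here. In this section, $C$ depends only on $K$.

\begin{theorem}\label{thm:global}
For every $K\ge1$ there exist $P\ge4K$ and $\eps_0>0$ with the following property. If $\eps\le\eps_0$ and $\fin\in\mathcal D_K$, then the solution of \eqref{EV} exists for all $t\ge0$. Every characteristic starting in $\{|x|\le K,\ |v|\le2K\}$ satisfies $|v(t)|\le P$ for all $t\ge0$. In particular $f(t)\in\mathcal A_P$, and $\rho$ and $(|\lambda|+|\mu|)/\eps$ are bounded for all time by a constant depending only on $K$.
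\end{theorem}

\begin{proof}
We may assume $\eps\le1$, so that $M\le\bar M$ for some $\bar M=\bar M(K)$. Fix $Q$ with $Q^2\ge\max(16K^3,32\bar M)$. The constant $P\ge4K$ is chosen in Step 3. We then take $\eps$ small in terms of $K$ and $P$, and in particular $\eps P^5\le1$.

Write $U_-=\max(-U,0)$. Suppose that, on some time interval starting at $0$, all the characteristics in the statement satisfy
\begin{equation}\label{boot}
|v|\le P,\qquad rU_-^2\le Q^2 .
\end{equation}
These characteristics include those that carry $f$. Both quantities in \eqref{boot} are continuous on phase space, and initially $|v|\le P/2$ and $rU_-^2\le Q^2/4$. We will show that \eqref{boot} implies
\begin{equation}\label{better}
|v|\le P/2,\qquad rU_-^2\le(3Q/4)^2 .
\end{equation}
By density it is enough to do so for $L>0$.

\textbf{Step 1} (Bounds on the fields.) By \eqref{boot}, $\la v\ra\le\sqrt2$, $\rho\le CP^3$ and $\Theta\le CP^5$. Thus $m\le\min(\bar M,CP^3r^3)$, and
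\begin{equation}\label{fields}
\frac mr\le CP,\qquad \int_0^\infty\sup_t\frac{m}{r^2}\,dr\le CP .
\end{equation}
For small $\eps$ we get $3\eps m/r\le1/2$ and $e^{2\lambda}\le2$.

\textbf{Step 2} (The ingoing speed.) Consider a characteristic at a time when $U\le0$. Then $D\ge\bar w\la v\ra$, so $D_-\le\sqrt2\,\bar w_-$. Thus only ingoing particles contribute to $D_-$, and by \eqref{boot} they satisfy $\bar w_-\le\sqrt2\,Q/\sqrt r$. Since $f\le K$, and $L\le K^4$ on the support of $f$,
$$r^2\int D_-f\,d\bar v\le CQ^2/r .$$
We have $|D|\le2\sqrt2P$ and $|D|=D+2D_-$. By \eqref{dm},
$$4\pi r^2\Theta\le4P\cdot4\pi r^2e^{-\lambda}\int|D|f\,d\bar v\le-4P\frac{dm}{d\tau}+\frac{CPQ^2}r .$$
We insert this in \eqref{dU} and drop the term in $L$, which is nonnegative:
\begin{equation}\label{ingoing}
\frac{dU}{d\tau}\ge-\frac{\bar M+C\eps PQ^2}{r^2}+\frac{4\eps P}r\frac{dm}{d\tau}.
\end{equation}

Suppose that $U(\tau_1)<-\frac34Q/\sqrt{r_1}$, where $r_1=r(\tau_1)$. As $|U|\le P$, we have $r_1^{-1/2}\le2P/Q$. Let $\tau_0<\tau_1$ be the last time at which $U\ge-\frac12Q/\sqrt r$. On $[\tau_0,\tau_1]$ the radius decreases and $|U|\ge\frac12Q/\sqrt r$. Therefore
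$$\int_{\tau_0}^{\tau_1}\frac{d\tau}{r^2}\le\frac4{Q\sqrt{r_1}},\qquad
\int_{\tau_0}^{\tau_1}\frac1r\frac{dm}{d\tau}\,d\tau=\Bigl[\frac mr\Bigr]_{\tau_0}^{\tau_1}+\int_{\tau_0}^{\tau_1}\frac{mU}{r^2}\,d\tau\ge-\frac{\bar M}{r_1}.$$
Integrating \eqref{ingoing}, we find
$$\sqrt{r_1}\,|U(\tau_1)|\le\frac Q2+\frac{4\bar M}Q+C\eps PQ+\frac{8\eps P^2\bar M}Q\le\frac34Q$$
for small $\eps$. This is a contradiction, and the second bound in \eqref{better} follows.

\textbf{Step 3} (The momentum.) Let $W=\frac12(U^2+L/r^2)$, so that $|v|^2\le4W$. By \eqref{dU},
\begin{equation}\label{dW}
\frac{dW}{d\tau}=-U\Bigl(\frac m{r^2}\Bigl(1+\frac{3\eps L}{r^2}\Bigr)+4\pi\eps r\Theta\Bigr).
\end{equation}
Since $\Theta\ge0$, $W$ does not increase while $U\ge0$. Initially $W\le C$. So it suffices to bound $W$ at a time $\tau_1$ with $U(\tau_1)<0$.

If $U\le0$ and $r\ge1$, then $W\le\frac12(Q^2+4K^4)\le C$ by \eqref{boot}. We may thus assume $r(\tau_1)<1$. Let $(\tau_0,\tau_1]$ be the largest interval on which $U<0$ and $r<1$. If $\tau_0$ is the initial time, or if $r(\tau_0)=1$, then $W(\tau_0)\le C$. Otherwise $U=0$ and $dU/d\tau\le0$ at $\tau_0$. In that case \eqref{dU} and \eqref{fields} give
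$$W(\tau_0)=\frac L{2r^2}\le\frac mr+4\pi\eps r^2\Theta\le C(P+\eps P^5).$$
On $(\tau_0,\tau_1]$ the radius is monotone and less than $1$, and $\eps L/r^2\le1$. By \eqref{dW} and \eqref{fields},
$$W(\tau_1)-W(\tau_0)\le C(P+\eps P^5).$$
We conclude that $|v|^2\le C_2P$, where $C_2$ depends only on $K$. The choice $P=\max(4K,4C_2)$ completes the proof of \eqref{better}.

\textbf{Step 4} (Conclusion.) By continuity, \eqref{boot} holds as long as the solution exists. The continuation criterion of \cite{RR1} shows that the solution is global. The bounds on $\rho$ and $\lambda$ were obtained in Step 1. The bound on $\mu$ follows from \eqref{EV} and \eqref{fields}, since $4\pi rp\le P^2m'/r$ and $\int_0^\infty m'/r\,dr=\int_0^\infty m/r^2\,dr$.
\end{proof}

\section{Nonlinear stability of static solutions}\label{sec:stab}
From now on $P=P(K)$ is given by Theorem \ref{thm:global}, so all constants depend only on $K$.

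\subsection{Stability for general initial data}
\begin{theorem}\label{thm:stab}
For every $K\ge1$ there exist $\eps_0>0$ and $C$ with the following property. Let $\eps\le\eps_0$, $f_0\in\mathcal S_K$ and $\fin\in\mathcal D_K$, and put $d=\|\fin-f_0\|_{L^1(\R^6)}$. Then the solution of \eqref{EV} with datum $\fin$ is global, and for all $t\ge0$,
$$\|f(t)-f_0\|_{L^1(\R^6)}\le Cd^{1/2},\qquad \|\lambda(t)-\lambda_0\|_\infty+\|\mu(t)-\mu_0\|_\infty\le C\eps\,d^{1/3}.$$
\end{theorem}

\begin{proof}
The solution is global by Theorem \ref{thm:global}. The rest of the proof has three steps.

\textbf{Step 1} (A rearrangement close to the solution.) Let $X_t$ be its characteristic flow in the variables $(r,\xi,L)$. Then $F(t)=F(0)\circ X_t^{-1}$. We define
$$g(t)=F_0\circ X_t^{-1}.$$
By Lemma \ref{le:char} (i), $g(t)$ is a rearrangement of $F_0$. In the metric of $\fin$, the points of the support of $F_0$ have $|x|\le K$ and $|v|\le2K$. Hence $g(t)\in\mathcal C_P$ by Theorem \ref{thm:global}. By Lemmas \ref{le:char} and \ref{le:dist},
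$$\|F(t)-g(t)\|_1=\|F(0)-F_0\|_1\le2d .$$
We now drop $t$ from the notation. As $[\,|F-g|\,]\le C$, and $|E|\le C$ on $\Omega$, Hardy's inequality gives
\begin{equation}\label{close}
|G(F)-G(g)|+\|\sigma_F-\sigma_g\|^2+\|(\Delta_F-\Delta_g)/r\|^2\le Cd .
\end{equation}

\textbf{Step 2} (The distribution function.) The quantity $\mathcal H(f)$ is conserved, and Proposition \ref{prop:exp} at $t=0$ shows that $\mathcal H(f)\le Cd$. At time $t$ we combine the same proposition with \eqref{close} and Theorem \ref{thm:coer}:
\begin{align*}
\mathcal H(f)&\ge G(g)-\Bigl(1+\frac\kappa2\Bigr)\tfrac12\|\Delta_g/r\|^2-C\eps\|\sigma_g\|^2-Cd\\
&\ge\Bigl(\frac\kappa2-C\eps\Bigr)G(g)-Cd .
\end{align*}
For small $\eps$ this gives $G(g)\le Cd$. By \eqref{coer}, $\|g-F_0\|_1\le Cd^{1/2}$. Since $d\le C$, we obtain $\|F-F_0\|_1\le Cd^{1/2}$. Lemma \ref{le:dist} yields the first estimate.

\textbf{Step 3} (The metric.) Put $d_t=\|f(t)-f_0\|_{L^1}$. The function $\int|f-f_0|\,dv$ is bounded by $C$ and has integral $d_t$. Hence $|m-m_0|\le C\min(r^3,d_t)$, and
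$$\sup_r\frac{|m-m_0|}r+\int_0^\infty\Bigl(\frac{|m-m_0|}{r^2}+r|p-p_0|\Bigr)dr\le Cd_t^{2/3}.$$
The formulas for $\lambda$ and $\mu'$ in \eqref{EV} give $|\lambda-\lambda_0|+|\mu-\mu_0|\le C\eps d_t^{2/3}$. The second estimate now follows from the first.
\end{proof}

\subsection{Polytropes and the King model}
We finally recall why the classical models belong to $\mathcal S_K$, with $K$ independent of $\eps$. Let $\Phi$ be continuous and nondecreasing, zero on $(-\infty,0]$ and positive on $(0,\infty)$. The ansatz
$$f_0=\Phi\bigl(\eps^{-1}(1-e^{-\eps y(r)}\la v\ra)\bigr),\qquad \mu_0=\eps\bigl(y(\infty)-y\bigr),$$
is of the form \eqref{static}. It reduces the static equations to
$$y'=-\frac{m_0/r^2+4\pi\eps rp_0}{1-2\eps m_0/r},\qquad y(0)=y_0>0,$$
where $\rho_0$ and $p_0$ are functions of $y$ and $\eps$. At $\eps=0$ this is the equation of the Newtonian model $\Phi(y-|v|^2/2)$.

Suppose that the Newtonian model has finite radius. Then $y$ has a simple zero there, and by continuous dependence the zero persists for small $\eps$. This is the construction of \cite{RR3}. The radius, the height and the momentum support of $f_0$ stay bounded as $\eps\to0$, and the mass stays bounded away from zero. After truncating $\Phi$ above the range that is attained, (A1)--(A3) hold with a fixed $K$.

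Theorem \ref{thm:stab} therefore applies to the polytropes $\Phi(u)=u_+^k$ with $0<k<7/2$, and to the King model $\Phi(u)=(e^u-1)_+$, for every $y_0$ and all small $\eps$. The redshift from the center to the surface is $e^{\eps y_0}-1$. In units with $c=1$, rescaling shows that every polytrope with $0<k<7/2$ and sufficiently small central redshift is nonlinearly stable under spherically symmetric perturbations. The same holds for the King profile with fixed parameters, whose rescaled form $\eps^{-1}(e^{\eps u}-1)_+$ tends to the polytrope with $k=1$.

\end{document}
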